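\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathscr{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Sym}{Sym}
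\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Affinity of differential operators and positivity of the tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth complex projective $\dd$-affine variety is Fano,
with nef and big tangent bundle. Consequently, in dimension at most five, the
projective $\dd$-affine manifolds are exactly the flag varieties. The proof
reduces the sheaf of differential operators modulo a prime and pulls it back to
a cone over a curve.
\end{abstract}

\maketitle

{\small
\tableofcontents
}

\section{Introduction}

\subsection{}
A smooth variety $X$ is \emph{$\dd$-affine} if taking global sections is an
equivalence from quasi-coherent $\dd_X$-modules to modules over
$\Gamma(X,\dd_X)$. Beilinson and Bernstein \cite{BB} showed that every complex
flag variety $G/P$ has this property. No other smooth complex projective
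example has been found, and it is a long-standing problem to decide whether one
exists. Thomsen \cite{Thomsen} answered the question for toric varieties. The
strongest general results that we know of are due to Langer \cite{Langer}. He
proved that a smooth complex projective $\dd$-affine variety is algebraically
simply connected and uniruled, and that the only surfaces that occur are $\PP^2$
and $\PP^1\times\PP^1$. To our knowledge, the classification was open from
dimension three onwards, and it was not known whether such a variety must be
Fano.

\subsection{}
Let $X$ be a smooth complex projective variety, with tangent bundle $\Theta_X$.
We allow sheaves of twisted differential operators $\dd^{\omega}_X$, where
$\omega$ is a complex linear combination of first Chern classes of line
bundles. The sheaf $\dd_X^{\omega}$ is \emph{affine} if the global sections
functor $\Gamma$ is an equivalence as above. In that case $\Gamma$ is exact. It
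is also \emph{conservative}, meaning that it kills no non-zero module. Each of
these two properties forces a positivity property of $\Theta_X$.

\begin{thm}\label{thm:main}
Let $X$ and $\omega$ be as above.
\begin{enumerate}
\item If $\Gamma$ is exact on $\dd_X^{\omega}$-modules, then $\Theta_X$ is nef.
\item If $\Gamma$ is conservative on $\dd_X^{\omega}$-modules, then $\Theta_X$
is big.
\end{enumerate}
Hence, if $\dd^{\omega}_X$ is affine, then $X$ is a Fano variety with nef and
big tangent bundle.
\end{thm}

Campana and Peternell \cite{CP} conjectured that a Fano manifold with nef
tangent bundle is a flag variety. By Theorem \ref{thm:main}, their conjecture
implies that there are no further projective $\dd$-affine manifolds. Its known
cases give the following unconditional statement.

\begin{cor}\label{cor:flag}
Let $X$ be a smooth complex projective variety of dimension $n$ and Picard
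number $\rho$. Assume that $n\le 5$, or more generally that $\rho>n-5$, or else
that $X$ is a complete intersection in projective space. Then $X$ is
$\dd$-affine if and only if it is a flag variety.
\end{cor}

A localization theorem of Braden, Proudfoot and Webster \cite{BPW} supplies a
converse to Theorem \ref{thm:main}. Together, the two results describe the
projective manifolds that carry an affine sheaf of twisted differential
operators, in every dimension.

\begin{cor}\label{cor:iff}
There exists $\omega$ such that $\dd_X^{\omega}$ is affine if and only if
$\Theta_X$ is nef and big.
\end{cor}

We do not prove that $X$ is a flag variety in every dimension. Corollary
\ref{cor:iff} shows that, once twists are allowed, this assertion is equivalent
to the Campana--Peternell conjecture for manifolds with big tangent bundle.

\subsection{}
Our argument has a parallel in the work of Bellamy and Martino \cite{BM} on Cherednik
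algebras on $\PP(V)$. They describe twisted sheaves by descent along a torus
bundle, pull modules back to the cone over $\PP(V)$, and deduce affinity from
the fact that certain Euler weights are bounded on one side. Here a similar bound acts
in the opposite direction, as an obstruction. If $\Theta_X$ is not nef, then
$T^*X$ contains a two-dimensional cone over a curve on which the weights of
global sections are bounded, while those of local sections are not. On the other
hand, exactness of $\Gamma$ implies that the global operators generate
$\dd_X^{\omega}$ over $\cO_X$.

In characteristic zero these two facts cannot be compared, because
$\dd_X^\omega$ cannot be pulled back to a subvariety of $T^*X$. In
characteristic $p$ it can, since it is then a vector bundle on the Frobenius
twist of $T^*X$, by Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}. Affinity
need not survive reduction modulo $p$. The point of the proof is that generation
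by global operators does survive, because it amounts to finitely many
identities.

The splitting used in Proposition \ref{prop:exact} goes back to \cite{BB}. Part
(2) of Theorem \ref{thm:main} is elementary. It is close in spirit to Hsiao's
observation \cite{Hsiao} that $\dd$-simplicity of a section ring makes the
tangent bundle big.

\subsection{}
The argument also applies to Etingof's sheaves of Cherednik algebras
\cite{Etingof}. It limits the varieties on which an affinity theorem like that
of \cite{BM} can hold.

\begin{thm}\label{thm:cherednik}
Let a finite group $W$ act faithfully on $X$, and let $\omega$ be a complex
linear combination of first Chern classes of $W$-equivariant line bundles. Then,
for every parameter $\bc$, Theorem \ref{thm:main} holds with the sheaf of
Cherednik algebras $\cH_{\omega,\bc}(X,W)$ in place of $\dd_X^{\omega}$.
\end{thm}

The facts that we need about nef and big tangent bundles are collected in the
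appendix.

\section{Sheaves of operators}

This section shows that exactness of $\Gamma$ forces generation by global
operators.

\subsection{Conventions}
Varieties are irreducible and defined over an algebraically closed field $k$.
For $X$ smooth, $\dd_X$ is the enveloping algebra of the Lie algebroid
$\Theta_X$. In \'etale coordinates $x_1,\dots,x_n$ it is a free $\cO_X$-module
on the monomials $\pa^{\alpha}$. In particular, it contains no divided powers
when $k$ has positive characteristic. Modules are left modules, quasi-coherent
over the structure sheaf.

\subsection{Twists}\label{sec:twists}
Let $L_1,\dots,L_r$ be line bundles on $X$ and let $\chi\in k^r$. The $L_i$
define a principal bundle for a torus of rank $r$. We write $\dd_X^{\chi}$ for
the quantum Hamiltonian reduction at $\chi$ of the differential operators on
this bundle; see the appendix of \cite{BM}. Explicitly, trivialize the $L_i$ on
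an open cover $\{U_a\}$, with transition functions $u_{i,ab}$. Then
$\dd_X^\chi$ is obtained by gluing the sheaves $\dd_{U_a}$ along the
$\cO$-linear algebra automorphisms
\begin{equation}\label{eq:glue}
\xi\longmapsto \xi+\sum_{i=1}^r\chi_i\,\frac{\xi(u_{i,ab})}{u_{i,ab}},
\qquad \xi\in\Theta_X .
\end{equation}
This description makes sense over any ring containing the $\chi_i$. Over $\C$
it gives $\dd_X^{\omega}$, with $\omega=\sum_i\chi_i c_1(L_i)$.

\subsection{}
The following notion covers both differential operators and Cherednik algebras.

\begin{defn}
A \emph{sheaf of operators} on a projective variety $B$ is a sheaf of
$k$-algebras $\cA$, with an exhaustive algebra filtration
$0=\cF^{-1}\subset\cF^0\subset\cF^1\subset\cdots$, such that:
\begin{enumerate}
\item $\cO_B$ is a subalgebra of $\cF^0$, and $[\cO_B,\cF^i]\subset\cF^{i-1}$
for all $i$;
\item each $\cF^i$ is coherent as a left and as a right $\cO_B$-module;
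\item $\cA$ is generated as an algebra by $\cF^1$.
\end{enumerate}
\end{defn}

We put $A=\Gamma(B,\cA)$, and write $A\cdot\cO_B$ for the \emph{right}
$\cO_B$-submodule of $\cA$ generated by $A$. The basic example is
$\cA=\dd_X^{\chi}$ on $B=X$, with the order filtration.

\begin{lem}\label{lem:gen}
If $\cF^1\subset A\cdot\cO_B$, then $\cA=A\cdot\cO_B$.
\end{lem}

\begin{proof}
Let $P\in A$, and let $g\in\cO_B$ and $\xi\in\cF^1$ be local sections. Then
$g\xi$ lies in $\cF^1$, so locally $g\xi=\sum_jQ_jg_j$ with $Q_j\in A$ and
$g_j\in\cO_B$. Therefore $(Pg)\xi=\sum_j(PQ_j)g_j$ belongs to $A\cdot\cO_B$.
Since $\cF^1$ generates $\cA$, the subsheaf $A\cdot\cO_B$ is a right ideal. It
contains $1$.
\end{proof}

\begin{prop}\label{prop:exact}
If $\Gamma$ is exact on $\cA$-modules, then $\cF^1\subset A\cdot\cO_B$.
\end{prop}

\begin{proof}
Tensor products are over $\cO_B$. For a line bundle $L$ there is an exact
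sequence of bimodules
$$
0\to L\otimes\cF^0\to L\otimes\cF^1\to L\otimes(\cF^1/\cF^0)\to 0 .
$$
On each outer term the left and right actions of $\cO_B$ agree. By Serre's
theorems we may choose $L$ so that $L$ and both outer terms are globally
generated, and $H^1(B,L\otimes\cF^0)=0$. Then $L\otimes\cF^1$ is generated, as a
right $\cO_B$-module, by finitely many global sections $Q_j$.

Let $s_1,\dots,s_m$ be global sections generating $L$. They define a surjection
of left $\cA$-modules
$$
(\cA\otimes L^{-1})^{\oplus m}\longrightarrow\cA,\qquad
(P_i)\longmapsto\sum_iP_is_i .
$$
As $\Gamma$ is exact, there are $P_i\in\Gamma(B,\cA\otimes L^{-1})$ with
$\sum_iP_is_i=1$.

Multiplication gives a pairing
$(\cA\otimes L^{-1})\times(L\otimes\cA)\to\cA$, and each product $P_iQ_j$ lies
in $A$. Let $\xi$ be a local section of $\cF^1$. Locally we can write
$s_i\otimes\xi=\sum_jQ_jg_{ij}$ with $g_{ij}\in\cO_B$. Hence
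$$
\xi=\sum_iP_i\,(s_i\otimes\xi)=\sum_{i,j}(P_iQ_j)\,g_{ij}\in A\cdot\cO_B .
\qedhere
$$
\end{proof}

\section{Pull-back to a cone}

Here $k$ has characteristic $p>0$. We show that generation by global operators
makes the tangent bundle nef.

\subsection{A bound on weights}
Let $\cL$ be a line bundle on a smooth projective curve $C$, and let $S$ be its
total space. The functions on $S$ of weight $j$ for the fiberwise Euler action
are the sections of $\cL^{-j}$.

\begin{lem}\label{lem:weights}
If $\deg\cL>0$, then $\Gamma(S,\cV)$ is finite-dimensional for every vector
bundle $\cV$ on $S$.
\end{lem}

\begin{proof}
Let $\cI$ be the ideal of the zero section. Then
$\cI^j\cV/\cI^{j+1}\cV\simeq\cV|_C\otimes\cL^{-j}$. There is $j_0$ such that
this bundle has no non-zero section for any $j\ge j_0$. So a global section of
$\cI^{j_0}\cV$ lies in $\cI^j\cV$ for all $j$. By Krull's theorem it vanishes
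near the zero section, and hence on all of $S$. Thus $\Gamma(S,\cV)$ embeds in
the finite-dimensional space $\Gamma(S,\cV/\cI^{j_0}\cV)$.
\end{proof}

\subsection{The $p$-center}
Let $X$ be a smooth projective variety, with an action of a finite group $W$,
and put $B=X/W$. Only $W=1$ is needed for Theorem \ref{thm:main}. We write
$X^{(1)}$ for the Frobenius twist. It has the same underlying space as $X$, and
structure sheaf $\cO_X^p\subset\cO_X$. Let
$$
q:\mathbf{T}:=T^*X^{(1)}/W\longrightarrow B^{(1)}
$$
be the projection, which is an affine morphism, and set
$\cZ=q_*\cO_{\mathbf T}$.

\begin{defn}
A sheaf of operators $\cA$ on $B$ has \emph{untwisted center} if the inclusion
$\cO_B^p\subset\cA$ extends to an embedding of $\cZ$ in the center of $\cA$, and
$\cA$ is locally a finitely generated $\cZ$-module.
\end{defn}

\begin{lem}\label{lem:center}
If $W=1$ and $\chi\in\Fp^r$, then $\dd_X^{\chi}$ has untwisted center.
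\end{lem}

\begin{proof}
By \cite[Lemma 1.3.2 and Theorem 2.2.3]{BMR}, the maps $g\mapsto g^p$ and
$\xi\mapsto\xi^p-\xi^{[p]}$ identify $\cZ$ with the center of $\dd_X$, and
$\dd_X$ is locally free of finite rank over $\cZ$. This is the case $\chi=0$. In
general, lift each $\chi_i$ to an integer $m_i$. Then \eqref{eq:glue} is
conjugation by the unit $\prod_iu_{i,ab}^{m_i}$. Being inner, it is the identity
on the center, so the local identifications glue.
\end{proof}

\subsection{}
The next statement is the heart of the proof.

\begin{prop}\label{prop:cone}
Let $\cA$ be a sheaf of operators on $B=X/W$ with untwisted center. If
$\cA=A\cdot\cO_B$, then $\Theta_X$ is nef.
\end{prop}

\begin{proof}
Suppose not. Since $X$ and $X^{(1)}$ are isomorphic as abstract schemes, the
tangent bundle of $X^{(1)}$ is not nef either. By section \ref{sec:nef}, there
is a smooth projective curve $C$, a morphism $f:C\to X^{(1)}$, and a line
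subbundle $\cL\subset f^*\Omega^1_{X^{(1)}}$ of positive degree. A trivial
bundle has no such subbundle, so $f$ is non-constant and hence finite. Let $S$
be the total space of $\cL$. The composite
$$
\nu:S\hookrightarrow C\times_{X^{(1)}}T^*X^{(1)}\longrightarrow
T^*X^{(1)}\longrightarrow\mathbf T
$$
is finite. Its image $\Sigma$, with the reduced structure, is a closed
irreducible surface in $\mathbf T$, and $q(\Sigma)$ is a curve.

We regard $\cA$ as a coherent sheaf on $\mathbf T$. Its support is all of
$\mathbf T$, because $\cZ\subset\cA$. Let $\cM$ be the quotient of
$\cA\otimes_{\cO_{\mathbf T}}\cO_\Sigma$ by its $\cO_\Sigma$-torsion. This is a
non-zero, torsion-free coherent sheaf on $\Sigma$.

First we bound the global sections of $\cM$. The double dual $\cV$ of $\nu^*\cM$
is a reflexive sheaf on a smooth surface, so it is a vector bundle. The natural
map $\cM\to\nu_*\cV$ is injective at the generic point of $\Sigma$, and
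therefore injective. By Lemma \ref{lem:weights}, the space $\Gamma(\Sigma,\cM)$
is finite-dimensional.

Next, right multiplication by $\cO_B$ on $\cA$ commutes with $\cZ$. Hence
$q_*\cM$ is a quotient of $\cA$ as a right $\cO_B$-module. Since
$\cA=A\cdot\cO_B$, this quotient is generated over $\cO_B$ by the image of $A$,
which lies in the finite-dimensional space $\Gamma(\Sigma,\cM)$. As $\cO_B$ is
finite over $\cO_B^p$, it follows that $q_*\cM$ is coherent on $B^{(1)}$.

Finally, let $U\subset B^{(1)}$ be an affine open set meeting $q(\Sigma)$, and
put $\Sigma_U=\Sigma\cap q^{-1}(U)$. A non-zero section of $\cM$ over $\Sigma_U$
defines an embedding of $\cO(\Sigma_U)$ in $\cM(\Sigma_U)$. Thus $\cO(\Sigma_U)$
is a finite $\cO(U)$-module. This is impossible, because $q$ maps the surface
$\Sigma_U$ into a curve.
\end{proof}

\section{Affinity on projective varieties}

We now return to a smooth projective variety $X$ over $\C$, of dimension $n$,
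and prove Theorem \ref{thm:main} and its corollaries.

\subsection{Reduction modulo $p$}
Lemma \ref{lem:center} requires the twist to reduce to the prime field. The
following standard fact arranges this, even when the $\chi_i$ are
transcendental.

\begin{lem}\label{lem:primes}
Every finitely generated subring $R\subset\C$ admits a homomorphism $R\to\Fp$
for some prime $p$.
\end{lem}

\begin{proof}
By the Nullstellensatz, $R\otimes\Q$ maps onto a number field $E$. The image of
$R$ lies in $\cO_E[1/N]$ for some integer $N>0$. Take a prime $p\nmid N$ that
splits completely in $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Write $\dd_X^\omega=\dd_X^{\chi}$ as in section \ref{sec:twists}. Assume that
$\Gamma$ is exact and that $\Theta_X$ is not nef. Choose a smooth projective
curve $C$, a morphism $f:C\to X$, and a line subbundle
$\cL\subset f^*\Omega_X^1$ of positive degree.

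Cover $X$ by finitely many affine open sets $U_a$, each carrying \'etale
coordinates and trivializations of the $L_i$. Let $\pa_{a,1},\dots,\pa_{a,n}$ be
the coordinate vector fields on $U_a$. By Proposition \ref{prop:exact}, there
are finitely many global operators $P_j\in\Gamma(X,\dd_X^\chi)$, and functions
$g_{a,i,j}\in\cO(U_a)$, such that
\begin{equation}\label{eq:certificate}
\pa_{a,i}=\sum_jP_j\,g_{a,i,j}\qquad\text{on } U_a,\text{ for all $a$ and $i$}.
\end{equation}
On $U_a$, each $P_j$ is a finite sum of functions times monomials in the
$\pa_{a,i}$. That these expressions agree on overlaps, and that
\eqref{eq:certificate} holds, is a finite list of identities between regular
functions.

Consequently there is a finitely generated subring $R\subset\C$, containing the
$\chi_i$, over which all of these objects and identities are defined. After
enlarging $R$, the models of $X$ and $C$ are smooth and projective over $R$ with
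geometrically connected fibers. We may also assume that the $U_a$ cover the
model of $X$, that the coordinates are \'etale over $R$, and that $\cL$ is a
subbundle.

Choose $R\to\Fp$ by Lemma \ref{lem:primes}, and base change to
$k=\overline{\mathbb F}_p$. We obtain a smooth projective variety $X_k$ and a
sheaf $\cA=\dd^{\chi}_{X_k}$ with $\chi\in\Fp^r$. The $P_j$ reduce to global
sections of $\cA$, and \eqref{eq:certificate} gives
$\cF^1\subset A\cdot\cO_{X_k}$. By Lemma \ref{lem:gen} we have
$\cA=A\cdot\cO_{X_k}$. By Lemma \ref{lem:center} and Proposition
\ref{prop:cone}, the bundle $\Theta_{X_k}$ is nef. But $\cL_k$ is a line
subbundle of $f_k^*\Omega^1_{X_k}$ of the same positive degree as $\cL$. This is
a contradiction.
\end{proof}

\subsection{Symbols}
Let $K=\C(X)$, and let $\dd_K$ be the generic stalk of $\dd_X^{\omega}$, viewed
as a constant sheaf. The principal symbol $\sigma(P)$ of a non-zero global
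operator $P$ is a non-zero element of the domain
$\cO(T^*X)=\bigoplus_j\Gamma(X,\Sym^j\Theta_X)$.

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $\varphi$ be a non-zero rational section of $\Sym^j\Theta_X$, and choose
$\Phi\in\dd_K$ with principal symbol $\varphi$. Let $\cI$ be the kernel of the
map of left modules
$$
\dd_X^{\omega}\longrightarrow\dd_K/\dd_X^{\omega},\qquad P\longmapsto P\Phi .
$$
The target is a torsion $\cO_X$-module and the source is torsion-free, so
$\cI\ne0$. Since $\Gamma$ is conservative, $\cI$ has a global section $P\neq0$.
Then $P\Phi$ is also a global operator, and $\varphi=\sigma(P\Phi)/\sigma(P)$.

Such elements $\varphi$ generate the function field of $T^*X$. Therefore this
field is the fraction field of $\cO(T^*X)$, which thus has transcendence degree
$2n$. By section \ref{sec:nef}, the bundle $\Theta_X$ is big.
\end{proof}

The last assertion of Theorem \ref{thm:main} now follows from Lemma
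\ref{lem:fano}.

\begin{rem}
Generation by global operators does not, by itself, imply bigness. On an abelian
variety the invariant vector fields generate $\dd_X$, and $\Theta_X$ is trivial.
\end{rem}

\subsection{Classification}
It remains to deduce the two corollaries.

\begin{proof}[Proof of Corollary \ref{cor:flag}]
Flag varieties are $\dd$-affine by \cite{BB}. Conversely, if $X$ is
$\dd$-affine, then it is Fano with nef tangent bundle by Theorem
\ref{thm:main}. Now apply Theorem \ref{thm:CP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
Necessity is Theorem \ref{thm:main}. Assume that $\Theta_X$ is nef and big. By
Lemma \ref{lem:fano}, $T^*X$ is a conical symplectic resolution for the scaling
action on the fibers. For any conical symplectic resolution, the quantization
with period $\lambda+m\eta$ is affine whenever $\eta$ is an ample class and
$m\gg0$ \cite[Corollary B.1]{BPW}. For a cotangent bundle, the modules in
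question are the coherent modules over a sheaf of twisted differential operators
on $X$ \cite[\S4]{BPW}. The equivalence extends to quasi-coherent modules by
taking filtered colimits. Since $X$ is Fano, every twist is a complex linear
combination of Chern classes of line bundles.
\end{proof}

\section{Sheaves of Cherednik algebras}

This section proves Theorem \ref{thm:cherednik}. The only new step is to
identify the $p$-center.

\subsection{}
We recall the construction from \cite{Etingof}, in the notation of \cite{BM}.
Let the $L_i$ be $W$-equivariant, so that $W$ acts on $\dd_X^{\chi}$. A
reflection is a pair $(w,Z)$, where $Z$ is a codimension one component of the
fixed locus of $w$. Let $\lambda_{w,Z}$ be the eigenvalue of $w$ on the conormal
bundle of $Z$, and let $\bc$ be a $W$-invariant function on the set of
reflections. For a local section $\xi$ of $\cF^1\dd_X^{\chi}$, with symbol
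$\bar\xi\in\Theta_X$, put
$$
D_\xi=\xi+\sum_{(w,Z)}\frac{2\bc(w,Z)}{1-\lambda_{w,Z}}\,
\frac{\bar\xi(f_Z)}{f_Z}\,(w-1),
$$
where $f_Z$ is a local equation of $Z$. The sheaf $\cH=\cH_{\omega,\bc}(X,W)$ on
$B=X/W$ is the subalgebra of $\dd_K\rtimes W$ generated by $\cO_X\rtimes W$ and
these Dunkl operators. By Etingof's PBW theorem, the order filtration satisfies
$\gr\cH=(\Sym\Theta_X)\rtimes W$. So $\cH$ is a sheaf of operators on $B$.

\subsection{Reduction modulo $p$}\label{sec:Hmodp}
Cover $X$ by finitely many $W$-stable affine open sets $U$ on which $\Theta_X$
is free and each $Z$ is principal. On each $U$, fix Dunkl operators
$D_1,\dots,D_n$ whose symbols form a basis of $\Theta_X$.

For each reflection hypersurface $Z$, let $W_Z$ be its pointwise stabilizer.
This is a cyclic group, of order $\ell$ say. Near the generic point of $Z$,
choose \'etale coordinates such that $x_1$ is an equation of $Z$ and a
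$W_Z$-eigenvector, while $x_2,\dots,x_n$ are $W_Z$-invariant. Trivialize the
$L_i$ there by $W_Z$-eigenvectors.

Choose a finitely generated ring $R\subset\C$ over which all this is defined,
together with the finitely many relations expressing that $[D_i,D_j]$ and
$wD_iw^{-1}$ lie in $\cF^1$. We include in $R$ the $\chi_i$, the values of
$\bc$, the $|W|$-th roots of unity, and the inverses of $|W|$ and of the
$1-\lambda_{w,Z}$. After enlarging $R$, the hypersurfaces $Z$ have smooth,
geometrically irreducible and pairwise distinct fibers, and the chosen
coordinates remain \'etale at their generic points.

Given $R\to\Fp\subset k$, let $\cH_k$ be generated by $\cO_{X_k}\rtimes W$ and
the reduced Dunkl operators. By the relations above, the elements $D^{\alpha}w$
span $\cH_k(U)$ as a left $\cO(U_k)$-module. They are independent because their
symbols are. So the PBW theorem holds for $\cH_k$, and it is a sheaf of
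operators on $X_k/W$.

For rational Cherednik algebras, the next statement is close to the computation
of the center in \cite{BFG}. As with the \'etale pull-backs of \cite{BM}, local
coordinates reduce it to rank one.

\begin{prop}\label{prop:Hcenter}
The sheaf $\cH_k$ has untwisted center.
\end{prop}

\begin{proof}
We drop the subscript $k$. By Lemma \ref{lem:center}, $\cZ$ is the sheaf of
$W$-invariant central elements of $\dd_X^{\chi}$, so it is central in
$\dd_K\rtimes W$. Its symbols are the $W$-invariant $p$-th powers in
$\Sym\Theta_X$, and $\gr\cH$ is finite over them. Thus it suffices to show that
every $z\in\cZ(U)$ lies in $\cH(U)$.

Since $\cH(U)$ is a free left $\cO(U)$-module, it is the intersection of the
modules $\cH_Z:=\cO_{X,Z}\cdot\cH(U)$, where $Z$ runs over the prime divisors of
$U$. If $Z$ is not a reflection hypersurface, then $\cH_Z$ contains all
differential operators regular at $Z$, so $z\in\cH_Z$. Let $Z$ be a reflection
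hypersurface, with coordinates as above, and write $x=x_1$. Put
$$
\kappa=\sum_{1\neq w\in W_Z}\frac{2\bc(w,Z)}{1-\lambda_{w,Z}}(w-1)\in\Fp[W_Z],
\qquad D=\pa_1+x^{-1}\kappa .
$$
The operators $D,\pa_2,\dots,\pa_n$ differ from Dunkl operators by terms regular
at $Z$, so they belong to $\cH_Z$. Their commutators with $\cO_{X,Z}$ lie in
$\cO_{X,Z}\rtimes W_Z$. It follows that $\cH_Z$ is stable under left
multiplication by these operators and by $\cO_{X,Z}\rtimes W_Z$. Hence it
contains the algebra $H$ that they generate.

The algebra $H$ contains $\theta:=x\pa_1=xD-\kappa$, and therefore
$x^p\pa_1^p=\theta^p-\theta$. We claim that it contains $\pa_1^{p\ell}$. Let
$\tau$ be the automorphism of $\Fp[W_Z]$ given by $y\mapsto xyx^{-1}$; it
satisfies $\tau^{\ell}=1$. Since $D=x^{-1}(\theta+\kappa)$, we have
$$
D^{N}=x^{-N}\prod_{i=0}^{N-1}\bigl(\theta-i+\tau^i(\kappa)\bigr),
$$
and the factors in the product commute. Take $N=p\ell$. The residues of $i$
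modulo $p$ and modulo $\ell$ then vary independently. Moreover $y^p=y$ for all
$y\in\Fp[W_Z]$, because $\Fp$ contains $\ell$ distinct $\ell$-th roots of unity.
Therefore
$$
D^{p\ell}=x^{-p\ell}\prod_{j=0}^{\ell-1}
\Bigl(\bigl(\theta+\tau^j(\kappa)\bigr)^p-\bigl(\theta+\tau^j(\kappa)\bigr)\Bigr)
=x^{-p\ell}(\theta^p-\theta)^{\ell}=\pa_1^{p\ell},
$$
which proves the claim.

Now write $z=\sum_\alpha g_\alpha^p\,\pa^{p\alpha}$ with $g_\alpha\in\cO_{X,Z}$.
As $z$ is $W_Z$-invariant, $g_\alpha$ transforms under $W_Z$ like
$x^{\alpha_1}$. Write $\alpha_1=a+b\ell$ with $0\le a<\ell$. The group $W_Z$
acts trivially on $Z$, so a non-zero $g_\alpha$ vanishes along $Z$ to an order
congruent to $a$ modulo $\ell$. Thus $g_\alpha=hx^a$ with $h\in\cO_{X,Z}$, and
$$
g_\alpha^p\,\pa^{p\alpha}
=h^p\,(x^p\pa_1^p)^a\,(\pa_1^{p\ell})^b\,
\pa_2^{p\alpha_2}\cdots\pa_n^{p\alpha_n}\in H .
$$
Hence $z\in\cH_Z$, as required.
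\end{proof}

\subsection{}
We can now repeat the two arguments of the previous section.

\begin{proof}[Proof of Theorem \ref{thm:cherednik}]
Assume that $\Gamma$ is exact and that $\Theta_X$ is not nef. On each $U$,
choose finitely many generators of $\cF^1\cH$ as a right $\cO_B$-module. By
Proposition \ref{prop:exact}, they are right $\cO_B$-linear combinations of
finitely many global sections of $\cH$. Enlarge the ring $R$ of section
\ref{sec:Hmodp} so that these sections and identities are defined over $R$, and
so that the generators generate over $R$. Include also a curve $f:C\to X$ and a
line subbundle of $f^*\Omega_X^1$ of positive degree. Reduce along a
homomorphism $R\to\Fp$. By Lemma \ref{lem:gen}, global sections generate $\cH_k$
as a right module over the structure sheaf of $X_k/W$. Propositions
\ref{prop:Hcenter} and \ref{prop:cone} show that $\Theta_{X_k}$ is nef, a
contradiction.

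Assume instead that $\Gamma$ is conservative. Let $\varphi$ be a non-zero
$W$-invariant rational section of $\Sym^j\Theta_X$. By averaging, it is the
symbol of a $W$-invariant $\Phi\in\dd_K$. As before, there is a global section
$P\ne0$ of $\cH$ such that $P\Phi$ is again a global section. Write
$\sigma(P)=\sum_w\sigma_ww$ with $\sigma_w\in\cO(T^*X)$. Then
$\sigma(P\Phi)=\sum_w\sigma_w\varphi\,w$, so every $\sigma_w\varphi$ lies in
$\cO(T^*X)$. Some $\sigma_w$ is non-zero, so $\varphi$ lies in the fraction
field of $\cO(T^*X)$. These $\varphi$ generate a field of transcendence degree
$2n$. Hence $\Theta_X$ is big. The final assertion follows from Lemma
\ref{lem:fano}.
\end{proof}

\section{Appendix: nef and big tangent bundles}

We record the known results on positivity that were used above.

\subsection{}\label{sec:nef}
Let $X$ be a smooth projective variety of dimension $n$. Let $\PP$ be the bundle
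of lines in $T^*X$, and let $\zeta$ be the class of $\cO_{\PP}(1)$. Then
$\Gamma(\PP,\cO_\PP(j))=\Gamma(X,\Sym^j\Theta_X)$ for $j\ge0$. The bundle
$\Theta_X$ is called \emph{nef}, or \emph{big}, if $\zeta$ is.

A map from a smooth projective curve $C$ to $\PP$ is the same as a map
$f:C\to X$ together with a line subbundle $\cL\subset f^*\Omega_X^1$. The degree
of $\zeta$ on $C$ is then $-\deg\cL$. So, in any characteristic, $\Theta_X$
fails to be nef exactly when some such $\cL$ has positive degree. Since
$\dim\PP=2n-1$, the bundle $\Theta_X$ is big exactly when the section ring
$\cO(T^*X)$ has transcendence degree $2n$.

\begin{lem}\label{lem:fano}
Let $k=\C$, and suppose that $\Theta_X$ is nef and big. Then $X$ is Fano, the
ring $\cO(T^*X)$ is finitely generated, and $T^*X\to\Spec\cO(T^*X)$ is
projective and birational.
\end{lem}

\begin{proof}
We have $-K_\PP=n\zeta$, which is nef and big. By Kawamata--Viehweg vanishing,
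$H^1(X,\cO_X)=H^1(\PP,\cO_\PP)=0$. The same holds for every finite \'etale cover
of $X$, since its tangent bundle is again nef and big. By the Main Theorem of
\cite{DPS}, a projective manifold with nef tangent bundle has a finite \'etale
cover whose Albanese map is a smooth fibration with Fano fibers. Here the
Albanese variety is a point. So the cover is Fano, and hence so is $X$.

By the base point free theorem, $\zeta$ is semiample. So $\cO(T^*X)$ is finitely
generated, and its homogeneous elements of positive degree have no common zero
outside the zero section. Therefore $T^*X\to X\times\Spec\cO(T^*X)$ is finite,
and $T^*X\to\Spec\cO(T^*X)$ is projective. The latter map has connected fibers,
and it is generically finite because $\zeta$ is big. Thus it is birational.
\end{proof}

\subsection{}
The following cases of the Campana--Peternell conjecture are known.

\begin{thm}\label{thm:CP}
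Let $X$ be a complex Fano manifold with nef tangent bundle, of dimension $n$ and
Picard number $\rho$. If $\rho>n-5$, or if $X$ is a complete intersection in
projective space, then $X$ is a flag variety.
\end{thm}

The first case is due to Kanemitsu \cite{Kan1,Kan2}, building on work of
Campana--Peternell, Mok, Hwang and Watanabe. The second is due to Pandharipande
\cite{Pand}. He proves it for all complete intersections that are rationally
connected and convex, meaning that $H^1(\PP^1,f^*\Theta_X)=0$ for every
$f:\PP^1\to X$. A Fano manifold with nef tangent bundle has both properties.

\end{document}
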